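\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathtools,enumitem,fullpage}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\bR{\mathbb R}
\def\bA{\mathbb A}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cR{\mathcal R}
\def\cX{\mathcal X}
\def\cZ{\mathcal Z}
\def\la{\langle}
\def\ra{\rangle}
\def\ud{\,\mathrm d}
\def\bal{\boldsymbol\alpha}

\title[Infinite time blow-up from compactly supported data]
{Infinite time blow-up from compactly supported data for the
energy-critical wave equation in dimension $5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that smooth compactly supported data can lead to blow-up in infinite time for the focusing energy-critical wave equation in dimension $5$, with bubbles concentrating at any $K$ prescribed points. We find two regimes, both stable with finite codimension. In the first, $K\geq2$ and the scales behave like $t^{-2}$, as in the radiation-free solutions of Jendrej and Martel. In the second, $K\geq1$ and the scales behave like $t^{-10/3}$. This regime is driven by the nonlinear late-time tail of the radiation, and it occurs already for radial data.
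\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}
This paper concerns the long time behavior of solutions of the focusing energy-critical wave equation
\begin{equation}\label{nlw}
\Box u:=\partial_t^2u-\Delta u=f(u),\qquad f(u)=|u|^{\frac43}u,\qquad x\in\bR^5 .
\end{equation}
We write $\vec u=(u,\partial_tu)$. The Cauchy problem is locally well-posed in $\cE=\dot H^1\times L^2$, see \cite{KM}. The positive stationary solutions are the bubbles
\[
W_{\lambda,y}(x)=\lambda^{-\frac32}W\Big(\frac{x-y}\lambda\Big),\qquad
W(x)=\Big(1+\frac{|x|^2}{15}\Big)^{-\frac32}.
\]
A bounded global solution splits asymptotically into a free wave and finitely many decoupled solitons. This is known at all large times for radial data \cite{DKM,JL}, and along a sequence of times in general \cite{DJKM}. We refer to \cite{CHS1,CHS2} for recent developments without symmetry. These theorems do not say how the scales of the solitons can behave. When one of them tends to zero, one says that the solution \emph{blows up in infinite time}.

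Such solutions were constructed for the energy-critical wave equation by Donninger and Krieger \cite{DK} in dimension $3$ and by Jendrej \cite{J2} in higher dimension, and for wave maps in \cite{HK,J2,Pi}. For \eqref{nlw}, Jendrej and Martel \cite{JM} obtained solutions without radiation that concentrate at any $K\geq2$ distinct points $z_k$, with scales $c_kt^{-2}$. The constants $c_k>0$ solve
\begin{equation}\label{ck}
6c_k^{\frac12}=15^{\frac32}\kappa\sum_{j\neq k}c_j^{\frac32}|z_j-z_k|^{-3},\qquad \kappa:=\frac{128}{105\pi},
\end{equation}
and this system has a solution for every choice of the points \cite[Lemma 3]{JM}. They conjectured that no other rate is possible for bubbles concentrating at distinct points. The rigidity of these radiation-free solutions is studied in \cite{JZZ}, and dimension $4$ is treated in \cite{GJZ}.

In all these constructions the behavior at $t=+\infty$ is prescribed and the equation is solved backwards. This gives no control on the support of the data, so waves may keep arriving from spatial infinity for all time. It also gives no information on stability. Forward constructions exist for blow-up in finite time \cite{HR}, for solitons that do not concentrate \cite{Be,KS}, and for the heat equation \cite{CDM}. We address three questions.
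\begin{enumerate}
\item Can a solution with smooth compactly supported data blow up in infinite time?
\item Is the dynamics of \cite{JM} stable, up to finitely many directions?
\item Is $t^{-2}$ the only rate that such data can produce?
\end{enumerate}

For a free wave $v$, that is, a solution of $\Box v=0$, we set
\begin{equation}\label{defA}
A(v):=\lim_{t\to\infty}t^{\frac23}\int_{\bR^5}f(v(t,x))\ud x,\qquad
\beta(v):=-\frac{2^{\frac{11}3}}{48\pi^2}A(v),\qquad
c(v):=\Big(\frac{9\kappa}{130}\beta(v)\Big)^2,
\end{equation}
whenever the limit exists. It does if $v$ has $C_c^\infty$ data, and there are radial $v$ of this kind with $A(v)<0$; see Section \ref{s:tail}.

\begin{theorem}\label{th:1}
Let $z_1,\dots,z_K$ be distinct points of $\bR^5$, let $v$ be a free wave with $C_c^\infty$ data, and let $\delta>0$. Assume one of the following.
\begin{enumerate}[label=\textup{(\Roman*)}]
\item $K\geq2$, $\sigma=2$, and $c_1,\dots,c_K>0$ satisfy \eqref{ck}.
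\item $K\geq1$, $\sigma=\frac{10}3$, and $A(v)<0$.
\end{enumerate}
Then there exist $T_0>0$, a solution $u$ of \eqref{nlw} on $[T_0,\infty)$ with $\vec u(T_0)\in C_c^\infty\times C_c^\infty$, and a free wave $v_+$ with $\|\vec v_+-\vec v\|_\cE<\delta$, such that
\begin{equation}\label{main}
\lim_{t\to\infty}\Big\|\vec u(t)-\vec v_+(t)-\sum_{k=1}^K\big(W_{c_kt^{-\sigma},z_k},0\big)\Big\|_\cE=0,
\qquad \|u(t)\|_{\dot H^2}\simeq t^\sigma .
\end{equation}
In case \textup{(II)}, $A(v_+)$ exists and is negative, and $c_1=\dots=c_K=c(v_+)$. If in addition $K=1$, $z_1=0$ and $v$ is radial, then $u$ can be taken radial.
\end{theorem}

Theorem \ref{th:1} is the case $\vec\varphi=0$ of the following stability result.

\begin{theorem}\label{th:2}
Under the assumptions of Theorem \ref{th:1}, for every large $T_0$ there is a continuous family of data $\vec u_{\bal}\in C_c^\infty\times C_c^\infty$, indexed by a closed ball in a normed space of dimension at most $13K$, with the following property. For every $\vec\varphi\in H^2\times H^1$ supported in $\{|x|\leq2T_0\}$ with $\|\vec\varphi\|_{H^2\times H^1}\leq T_0^{-5}$, there is $\bal$ such that the solution with $\vec u(T_0)=\vec u_{\bal}+\vec\varphi$ is defined on $[T_0,\infty)$ and satisfies \eqref{main}, with $v_+$ and $c_k$ as in Theorem \ref{th:1}. In the radial case, for radial $\vec\varphi$, three parameters suffice.
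\end{theorem}

To our knowledge, these are the first solutions of an energy-critical wave equation that blow up in infinite time from compactly supported data, and Theorem \ref{th:2} is the first stability result for such blow-up. Case (II) with $K\geq2$ shows that the conjecture of \cite{JM} fails once radiation is allowed, even for $C_c^\infty$ data and bubbles of one sign. It says nothing about the radiation-free form of that conjecture. We do not prove that $\bal$ is unique, nor that the two rates are the only ones.

\subsection{Notation}
The $L^2$ pairing is $\la\cdot,\cdot\ra$, and $\la x\ra=(1+|x|^2)^{1/2}$. We fix a smooth radial function $0\leq\chi\leq1$, equal to $1$ for $|x|\leq1$ and to $0$ for $|x|\geq2$, and use the same letter on $\bR$. Let
\[
\cH=(\dot H^1\cap\dot H^2)\times H^1,\qquad
\|h\|_*=\|\nabla h\|_{L^{10/7}}+\|\nabla h\|_{L^2}.
\]
Recall that $\dot H^1\subset L^{10/3}$ and $\dot H^2\subset L^{10}$. The Sobolev and H\"older inequalities give
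\begin{equation}\label{sob}
\|h\|_{H^1}\lesssim\|h\|_*,\qquad
\|f(w)\|_{W^{1,10/7}\cap H^1}\lesssim\|w\|_{\dot H^1\cap\dot H^2}^{7/3}.
\end{equation}
Moreover, $f:\dot H^1\cap\dot H^2\to H^1$ is Lipschitz on bounded sets. Thus \eqref{nlw} is locally well-posed in $\cH$, and a solution continues as long as it is bounded in $\cH$.

We put $G=(-\Delta)^{-1}$ and denote by $\cR$ the retarded inverse of $\Box$. With $r=|x-y|$,
\begin{gather}
\cR=I_3+\partial_tI_2,\qquad I_mh(t,x):=\frac1{8\pi^2}\int r^{-m}h(t-r,y)\ud y,\label{K1}\\
\cR h(t,x)=\frac1{8\pi^2}\int r^{-3}\big(3h+(y-x)\cdot\nabla h\big)(t-r,y)\ud y.\label{K2}
\end{gather}
The two formulas differ by an integration by parts in $r$. They contain the strong Huygens principle.

Let $V=f'(W)$ and $L=-\Delta-V$. For $\Gamma=(\lambda,y)$, let $\psi_0,\dots,\psi_5$ be the derivatives of $W_\Gamma$ with respect to the six components of $\Gamma$. Then $\la\psi_i,\psi_j\ra=m_i\delta_{ij}$, where $m_i>0$ does not depend on $\Gamma$. The kernel of $L$ in $\dot H^1$ is spanned by the $\psi_i$ at $\Gamma=(1,0)$. The operator $L$ has exactly one negative eigenvalue $-\nu^2$. It is simple, and its normalized eigenfunction $Y$ is radial and decays exponentially. See \cite{Rey} and \cite[Section 2]{JM}. We fix $\zeta_0,\dots,\zeta_5\in C_c^\infty$ such that, at $\Gamma=(1,0)$,
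\[
\la\psi_i,\zeta_j\ra=\delta_{ij},\qquad\la Y,\zeta_j\ra=0,
\]
with $\zeta_0$ radial and $\zeta_j$ odd for $j\geq1$.

\subsection{Finite dimensional dynamics}\label{s:ode}
We begin with a formal argument. Place a bubble in an exterior field that is almost equal to a constant $\Phi$ at the scale of the bubble, and project the equation on the $\psi_i$. A direct computation gives
\begin{equation}\label{moments}
\int f'(W_\Gamma)\psi_0=\partial_\lambda\int f(W_\Gamma)=\kappa m_0\lambda^{\frac12},\qquad
\int f'(W_\Gamma)\psi_i=0\quad(i\geq1).
\end{equation}
One therefore expects $\lambda''=\kappa\lambda^{1/2}\Phi$ and $y''=0$. This law appears in \cite{J1}, where $\Phi$ comes from a prescribed profile at a finite blow-up time, and in \cite{JM}, where $\Phi$ is the field of the other bubbles.

For compactly supported data there is another contribution. A free wave $v$ leaves every bounded set, but $f(v)$ scatters back and creates the field $\beta(v)t^{-11/3}$; see \cite{BCR,LO} for nonlinear tails of this type. Bubbles of scale $t^{-2}$ create a field of size $t^{-3}$, which dominates the tail. Bubbles of scale $t^{-10/3}$ create a field of size $t^{-5}$, which is dominated by it.

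This motivates the following definitions. Let $\Gamma=(\Gamma_1,\dots,\Gamma_K)$ with $\Gamma_k=(\lambda_k,y_k)$. Let $\mathbf F(t,\Gamma)\in\bR^{6K}$ have vanishing $y_k$-components, and $\lambda_k$-component
\[
15^{\frac32}\kappa\lambda_k^{\frac12}\sum_{j\neq k}\lambda_j^{\frac32}|z_j-z_k|^{-3}\quad\text{in case (I)},\qquad
\kappa\lambda_k^{\frac12}\beta(v)t^{-\frac{11}3}\quad\text{in case (II)}.
\]
In case (II) we put $c_k=c(v)$ until Section \ref{s:end}. Set
\[
\mu(t)=t^{-\sigma},\qquad\bar\Gamma_k(t)=(c_k\mu(t),z_k).
\]
In both cases $\bar\Gamma''=\mathbf F(t,\bar\Gamma)$, and the matrix $D=t^2\partial_\Gamma\mathbf F(t,\bar\Gamma)$ is constant. In the variables $\Xi=\mu^{-1}(\Gamma-\bar\Gamma,t(\Gamma'-\bar\Gamma'))$, the linearized system is
\[
t\,\Xi'=\bA\Xi,\qquad\bA=\begin{pmatrix}\sigma&1\\ D&\sigma+1\end{pmatrix}.
\]
In case (I), choose $\gamma\in(0,\frac16)$ so that $\bA+\gamma$ has no purely imaginary eigenvalue. In case (II), the eigenvalues of $\bA$ are $\frac{23}6\pm(\frac14+\ell)^{1/2}$ with $\ell\in\{0,\frac{65}9\}$. They are all positive, and we take $\gamma=0$. Define
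\[
(\epsilon(t),\eta(t))=(t^{-\frac16},t^{-\gamma})\quad\text{in case (I)},\qquad
(\epsilon(t),\eta(t))=(T_0^{-\frac16},T_0^{-\frac1{12}})\quad\text{in case (II)}.
\]
Write $\bR^{12K}=E^+\oplus E^-$ for the unstable and stable subspaces of $\bA+\gamma$. We give them Euclidean norms such that, for some $c_*>0$,
\begin{equation}\label{hyp}
\pm\,\xi\cdot(\bA+\gamma)\xi\geq c_*|\xi|^2\qquad(\xi\in E^\pm).
\end{equation}

Forward in time, the energy of the remainder does not decay, so the energy method of \cite{JM} does not apply. We estimate instead the \emph{source} of the remainder on dyadic time intervals. As in parabolic gluing \cite{CDM}, the source is split into inner and outer parts. The outer part decays by dispersion, and by the Huygens principle only its recent values reach the bubbles. The inner part is controlled by a local decay estimate for $\partial_t^2+L$ at the level of $\dot H^2$. These bounds are too weak to determine $\Gamma$, so the reduced system is derived separately, in an integrated sense, from an exact identity. A topological argument as in \cite{CMM,JM} removes the unstable directions.

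Section \ref{s:lin} contains the linear estimates and Section \ref{s:con} the proof of the theorems.

\section{Linear estimates}\label{s:lin}

\subsection{Local estimates for the free equation}
Given $0<\mu\leq1$ and $z\in\bR^5$, put $\rho(x)=(\mu^2+|x-z|^2)^{1/2}$ and
\[
\|g\|_\cX=\mu^{\frac12}\big(\|\rho^{-3}g\|_{L^2}^2+\|\rho^{-2}\nabla g\|_{L^2}^2\big)^{\frac12},\qquad
\|h\|_\cZ=\mu^{-\frac12}\|\rho\nabla h\|_{L^2}.
\]
The space $\cZ$ is the completion of $C_c^\infty$. Constant functions belong to $\cX$, with a norm independent of $\mu$. Hardy's inequality gives
\begin{equation}\label{hardy}
\|h\|_{L^2}\lesssim\mu^{\frac12}\|h\|_\cZ .
\end{equation}
For $\operatorname{Re}s\geq0$, let $R_0(s)=(-\Delta+s^2)^{-1}$, with kernel $(1+sr)e^{-sr}/(8\pi^2r^3)$. We use the classical limiting absorption and smoothing estimates \cite{Ag,KY}
\begin{equation}\label{lap}
\|\la x\ra^{-1}R_0(s)\la x\ra^{-1}\|_{L^2\to L^2}\lesssim(1+|s|)^{-1},\qquad
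\|\la x\ra^{-1}e^{it|\nabla|}\phi\|_{L^2_tL^2_x}\lesssim\|\phi\|_{L^2}.
\end{equation}
Norms in which time is integrated first, as in the next lemma, were used for wave equations in \cite{Be,BG}.

\begin{lemma}\label{le:free}
The following estimates hold uniformly in $\mu$, $z$ and $x$.
\begin{enumerate}
\item $\|\cR h\|_{L^2\cX}\lesssim\|h\|_{L^2\cZ}$ and
$\|\cR h(\cdot,x)\|_{L^2_t}+\|Gh(\cdot,x)\|_{L^2_t}\lesssim(\mu/\rho(x))^{\frac12}\|h\|_{L^2\cZ}$.
\item If $h$ is supported in $\{|x-z|\leq1\}$ and $w=\cR h$, then $\|\vec w\|_{L^\infty\cH}\lesssim\|h\|_{L^2\cZ}$.
\item $\|w\|_{L^2\cX}+\|w(\cdot,x)\|_{L^2_t}+\mu^{\frac12}\|\rho^{-1}\nabla^2w\|_{L^2L^2}
\lesssim\|\vec w(t_0)\|_\cH+\|\Box w\|_{L^1H^1}$.
\item $\|\cR h(\cdot,x)\|_{L^1_t}\lesssim\int\|h(t)\|_*\ud t$.
\end{enumerate}
Moreover, for $(\mu,z)=(1,0)$, $R_0(s):\cZ\to\cX$ is bounded uniformly in $\operatorname{Re}s\geq0$.
\end{lemma}

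\begin{proof}
For $h$ with values in $\mathbb C$ or in $L^2_t$, Hardy's inequality in $L^1$ and the Cauchy--Schwarz inequality give
\[
\int r^{-3}|h|\ud y\lesssim\int r^{-2}|\nabla h|\ud y
\leq\|r^{-2}\rho^{-1}\|_{L^2_y}\|\rho\nabla h\|_{L^2}\lesssim\rho(x)^{-\frac12}\|\rho\nabla h\|_{L^2}.
\]
With \eqref{K2} and Minkowski's inequality, this proves the pointwise bound in (i) and its analogue for $R_0(s)$. The gradient part of the $\cX$ norm is bounded by \eqref{lap} applied to $\nabla h$, followed by Plancherel's theorem and scaling. Since $r^{-2}\in L^2+L^{10/3}$, we also have $\int r^{-2}|\nabla h|\lesssim\|h\|_*$, which gives (iv).

The dual of the smoothing estimate reads, after scaling,
$\|\int e^{it|\nabla|}k(t)\ud t\|_{L^2}\lesssim\mu^{-1/2}\|\rho k\|_{L^2L^2}$.
Applying it to $\nabla h$ and to $h$, and using \eqref{hardy}, we get (ii).

By Duhamel's formula it suffices to prove (iii) for $w=e^{\pm it|\nabla|}\phi$. Polar coordinates in frequency and Plancherel's theorem in $t$ give $\|w(\cdot,x)\|_{L^2_t}\lesssim\|\phi\|_{\dot H^2}$. The other terms are bounded by the smoothing estimate for $\nabla^2\phi$ and the Hardy inequality $\|\rho^{-2}\nabla w\|_{L^2}\lesssim\|\rho^{-1}\nabla^2w\|_{L^2}$.
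\end{proof}

\subsection{Dispersion and nonlinear tails}\label{s:tail}
For $T\geq1$, we call \emph{$T$-block} a function $w$ on $[T,\infty)\times\bR^5$ that is supported in $\{|x|\leq2t\}$, satisfies $\Box w=0$ for $t\geq2T$, and has $[w]:=\sup_t\|\vec w(t)\|_\cH<\infty$. We extend it by zero for $t<T$. By the Huygens principle,
\begin{equation}\label{shell}
\operatorname{supp}w\subset\{||x|-t|\leq6T\}.
\end{equation}
We write $\|w\|_{L^p(\cC_{t,x})}$ for the $L^p$ norm of $y\mapsto w(t-|x-y|,y)$, the restriction of $w$ to a backward light cone.

\begin{lemma}\label{le:block}
Let $w$ be a $T$-block, $t\geq T$ and $|x|\leq T$. Then
\begin{gather}
\|w(t)\|_{L^p}\lesssim(T/t)^{2-\frac4p}[w]\quad(\tfrac{10}3<p<10),\qquad
\|\nabla_{t,x}w(t)\|_{L^p}\lesssim(T/t)^{2-\frac4p}[w]\quad(2<p<\tfrac{10}3),\label{disp}\\
\|w(t)\|_{L^{7/3}}+\|w\|_{L^{7/3}(\cC_{t,x})}\lesssim T(T/t)^{\frac27}[w].\label{cone}
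\end{gather}
\end{lemma}

\begin{proof}
For $t\leq4T$, \eqref{disp} is the Sobolev embedding. Let $t>4T$ and $s=t-2T$. Let $P_N$ be a Littlewood--Paley projection, composed with a smooth multiplier homogeneous of degree zero. By stationary phase, the kernel of $P_Ne^{\pm is|\nabla|}$ is $O(N^3s^{-2}\la N(s-|x|)\ra^{-2})$. A sphere meets a ball of radius $4T$ in area $O(T^4)$, so the $L^2$ norm of the kernel on such a ball is $O(N^{5/2}(T/t)^2)$. We use the Cauchy--Schwarz inequality and interpolate with the $L^2$ bound. For $\phi$ supported in $\{|x|\leq4T\}$ this gives
\[
\|P_Ne^{\pm is|\nabla|}\phi\|_{L^p}\lesssim(T/t)^{2-\frac4p}N^{\frac52-\frac5p}\|\phi\|_{L^2}.
\]
Take $\phi=\nabla_{t,x}w(2T)$ for $N\leq1$ and $\phi=\nabla\nabla_{t,x}w(2T)$ for $N>1$. Summing over dyadic $N$ gives \eqref{disp}.

The bound on $\|w(t)\|_{L^{7/3}}$ follows from \eqref{shell}, \eqref{disp} and Poincar\'e's inequality. The cone meets the support of $w$ only at times $t'\geq T$ with $|2t'-t|\leq7T$. These lie in an interval $I\subset[T,\infty)$ of length $7T$ on which $t'\gtrsim t$. It remains to integrate in $y$ the inequality
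\[
\sup_I|w(\cdot,y)|^{\frac73}\lesssim\int_I\big(T^{-1}|w|^{\frac73}+T^{\frac43}|\partial_tw|^{\frac73}\big)(t',y)\ud t'.\qedhere
\]
\end{proof}

Let $v$ be a free wave with $C_c^\infty$ data. For large $t$ it is supported in a shell $||y|-t|\leq C$, all its derivatives are $O(t^{-2})$, and
\[
v(t,y)=|y|^{-2}\,\mathsf G\big(|y|-t,y/|y|\big)+O(t^{-3}),
\]
where $\mathsf G\in C_c^\infty(\bR\times\mathbb S^4)$ is the radiation field \cite{Fr}. Hence $A(v)=\iint f(\mathsf G)$. For $\Psi\in C_c^\infty(\bR)$, the radial wave $v=r^{-1}\partial_r\big(r^{-1}(\Psi(t-r)-\Psi(t+r))\big)$ has $A(v)=-|\mathbb S^4|\int f(\Psi')$. This is negative for suitable $\Psi$. Put
\[
\tau_m(t)=\frac{A(v)}{16\pi^2}\Big(\frac t2\Big)^{-m-\frac23},\qquad\text{so that}\quad
\tau_3+\tau_2'=\beta(v)t^{-\frac{11}3}.
\]

\begin{lemma}\label{le:tail}
For $x$ in a bounded set, $m\in\{2,3\}$ and $t\to\infty$,
\[
I_mf(v)(t,x)=\tau_m(t)+O(t^{-m-\frac53}),\qquad
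|\cR f(v)(t,x)|+|\partial_t\cR f(v)(t,x)|\lesssim t^{-\frac83}.
\]
\end{lemma}

\begin{proof}
Write $y=x+r\omega$. The integrand in \eqref{K1} vanishes unless $r=\frac t2+O(1)$, and then
\[
f(v)(t-r,y)=(t/2)^{-\frac{14}3}f\big(\mathsf G(2r-t+x\cdot\omega,\omega)\big)+O(t^{-\frac{17}3}).
\]
Integrating against $r^{4-m}\ud r\ud\omega$ gives the first claim. The second follows from \eqref{K1}, since $f$ is $C^2$ and $|\partial_t^jf(v)|\lesssim t^{-14/3}$ for $j\leq2$.
\end{proof}

\subsection{Single potential}
In this subsection $(\mu,z)=(1,0)$. Define
\[
\Pi g=g-\sum_i\la g,\zeta_i\ra\psi_i-\la g,Y\ra Y .
\]
This operator is bounded on $\cX$ and vanishes on $Y$ and on $\ker L$.

\begin{lemma}\label{le:pot}
There is $C$ such that the following holds. Let $g\in L^2(\bR;\cX)$ and $\phi\in L^2(\bR;\ker L)$ vanish for $t<t_0$. Then for every $S$,
\[
\|\Pi g\|_{L^2((-\infty,S);\cX)}\leq C\|g-\cR(Vg-\phi)\|_{L^2((-\infty,S);\cX)}.
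\]
\end{lemma}

\begin{proof}
We first show that $B(s)=\Pi(1-R_0(s)V)^{-1}$ is bounded and analytic on $\operatorname{Re}s>0$, with values in the bounded operators on $\cX$.

Since $|\nabla^jV|\lesssim\la x\ra^{-4-j}$, multiplication by $V$ is bounded from $\cX$ to $\cZ$, and it is the limit in operator norm of its truncations to large balls. For compactly supported $h\in H^1$, the function $R_0(s)h$ is in $H^2_{\rm loc}$ and is $O(|x|^{-2})$ at infinity with its gradient, locally uniformly in $s$. By Lemma \ref{le:free} and the explicit kernel, $R_0(s):\cZ\to\cX$ is therefore strongly continuous on $\operatorname{Re}s\geq0$, and $R_0(s)V$ is compact on $\cX$ and continuous in norm. By \eqref{lap}, its norm tends to zero as $|s|\to\infty$.

Suppose $0\neq g=R_0(s)Vg$. If $\operatorname{Re}s>0$, then $g\in H^2$ and $Lg=-s^2g$, so $s=\nu$. The case $s\in i\bR\setminus\{0\}$ is impossible: an outgoing solution of this equation is an $L^2$ eigenfunction \cite{Ag}, and $L$ has no positive eigenvalue \cite{Ka}. So $1-R_0(s)V$ is invertible for $s\neq0,\nu$. Near $\nu$ its inverse is $1+(L+s^2)^{-1}V$. The polar part has range $\mathbb CY$ and is removed by $\Pi$.

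It remains to bound $B$ near $s=0$. We use the identity
\begin{equation}\label{ker}
(1-R_0(s)V)\psi=s^2R_0(s)\psi\qquad(\psi\in\ker L).
\end{equation}
If $B$ were unbounded, we could split off the component in $\ker L$ and normalize. We would obtain $s_n\to0$, functions $g_n$ orthogonal to all $\zeta_i$, and $\phi_n\in\ker L$ with
\[
\|g_n\|_\cX+\|\phi_n\|_{L^2}=1,\qquad(1-R_0(s_n)V)g_n+R_0(s_n)\phi_n\to0\quad\text{in }\cX .
\]
By compactness, a subsequence converges strongly to a nonzero solution of $g-GVg+G\phi=0$. Pairing with $V\bar\phi$ and using $GV\phi=\phi$ gives $\|\phi\|_{L^2}^2=0$. Then $g=GVg$ with $\la x\ra Vg\in L^2$, so $g\in\dot H^1$ and $Lg=0$. The orthogonality conditions force $g=0$, a contradiction.

Now let $F=g-\cR(Vg-\phi)$. By \eqref{ker}, the Laplace transforms satisfy $\hat F=(1-R_0V)(\hat g+s^{-2}\hat\phi)$, so $\Pi\hat g=B\hat F$. By the Plancherel and Paley--Wiener theorems, $B$ defines a bounded causal operator on $L^2(\bR;\cX)$. This is the claim.
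\end{proof}

\section{Construction of the blow-up solutions}\label{s:con}

Fix the data of Theorem \ref{th:1}. Choose $0<d\leq\frac1{10}$ with $|z_j-z_k|\geq10d$ for $j\neq k$, and set
\[
\chi_k=\chi\Big(\frac{\cdot-z_k}d\Big),\qquad\tilde\chi_k=\chi\Big(\frac{\cdot-z_k}{2d}\Big),\qquad B_k=\{|x-z_k|\leq4d\}.
\]
Let $\cX_k$, $\cZ_k$ and $\rho_k$ correspond to $(\mu(t),z_k)$. At comparable times these norms are equivalent.

We shall choose a large constant $M$, and then $T_0$ large. Constants denoted by $C$ depend neither on $M$ nor on $T_0$. Those implicit in $\lesssim$ and $O(\cdot)$ may depend on $M$. Until Section \ref{s:end}, $o(1)$ is a quantity that tends to zero as $T_0\to\infty$ for fixed $M$, uniformly in time and in the data. For instance, $\eta=o(1)$ and $\epsilon=o(\eta)$.

\subsection{Modulation and bootstrap}
Given a path $\Gamma(t)$, put $W_k=W_{\Gamma_k}$, $V_k=f'(W_k)$, and write
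\[
u=P+g,\qquad P=\chi(4x/t)\sum_kW_k .
\]
On $B_k$ we also use $g_k:=u-W_k=g+\sum_{j\neq k}W_j$. For a Schwartz function $\zeta$, let
$\ell_{k,\zeta}(w)=\int w(y_k+\lambda_kx)\zeta(x)\ud x$. If $\lambda_k\simeq\mu$, the Sobolev inequality gives
\begin{equation}\label{avg}
|\ell_{k,\zeta}(w)|+\mu|\ell_{k,\zeta}(\dot w)|\lesssim\mu^{-\frac12}\|(w,\dot w)\|_\cH .
\end{equation}
We determine $\Gamma$ by the orthogonality conditions
\begin{equation}\label{ortho}
\ell_{k,\zeta_i}(g_k)=0\qquad(1\leq k\leq K,\ 0\leq i\leq5).
\end{equation}
As long as $g_k$ is bounded in $H^2(B_k)$ and $\Gamma-\bar\Gamma=o(\mu)$, their Jacobian in $\Gamma_k$ is $-\lambda_k^{-5/2}(\mathrm{Id}+o(1))$. They then define a $C^2$ path that depends continuously on the solution. We also set
\[
a_k^\pm=\ell_{k,Y}\big(\chi_k(\nu g_k\pm\lambda_k\partial_tg_k)\big).
\]

Let $N_k=f(W_k+g_k)-f(W_k)-V_kg_k-f(g_k)$. On $B_k$,
\begin{equation}\label{eqgk}
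\Box g_k=V_kg_k-\partial_t^2W_k+N_k+f(g_k).
\end{equation}
For $t\geq T_0$ we split $\Box g=\sum_kh_k+H+e$, where
\begin{align*}
h_k&=\chi_k\big(V_kg_k-\partial_t^2W_k+N_k\big),\qquad H=\big(1-\chi(4x/t)\big)f(g),\\
e&=\Big(\chi(4x/t)-\sum_k\chi_k\Big)f(g)+\Big(1-\sum_k\chi_k\Big)\big(f(P+g)-f(g)-\Box P\big)\\
&\quad+\sum_k\chi_k\Big(f(g_k)-\sum_{j\neq k}\Box W_j\Big).
\end{align*}
Note that $e$ is supported in $\{|x|\leq t/2\}$. For $t<T_0$ we put $h_k=e=0$ and $H=\mathbf 1_{t>T_0/4}f(v)$. The purpose of this choice is to have the tail already present at time $T_0$.

We now define the data. Let $\bal=(\alpha_0,\alpha_1,\dots,\alpha_K)\in E^+\times\bR^K$ with $|\bal|:=\max_k|\alpha_k|\leq2$. At $t=T_0$, define $(\Gamma^0,\dot\Gamma^0)$ by
\[
\mu^{-1}\big(\Gamma^0-\bar\Gamma,\,T_0(\dot\Gamma^0-\bar\Gamma')\big)=\eta\,\alpha_0,
\]
and let $\vec P^0$ be the value of $\vec P(T_0)$ for $(\Gamma,\Gamma')=(\Gamma^0,\dot\Gamma^0)$. Let $\vec\theta$ be a mollification of $(\cR H,\partial_t\cR H)(T_0)$, within distance $T_0^{-5}$ of it in $\cH$. Set
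\[
\vec u_{\bal}=\vec P^0+\vec v(T_0)+\vec\theta
+T_0^{-\frac{13}6}\sum_k\alpha_k\,\chi_k\,Y\Big(\frac{\cdot-y_k^0}{\lambda_k^0}\Big)\Big(\frac1{2\nu},\frac1{2\lambda_k^0}\Big).
\]
Fix $\vec\varphi$ as in Theorem \ref{th:2}, and let $u$ be the solution with $\vec u(T_0)=\vec u_{\bal}+\vec\varphi$. It is supported in $\{|x|\leq t+T_0\}$.

\begin{lemma}\label{le:data}
At $t=T_0$, conditions \eqref{ortho} hold with
\begin{equation}\label{shift}
|\Gamma-\Gamma^0|+\mu|\Gamma'-\dot\Gamma^0|\leq C\mu^{\frac52}T_0^{-\frac83},\qquad
T_0^{\frac{13}6}(a_k^+,a_k^-)=(\alpha_k,0)+o(1).
\end{equation}
For $t\geq T_0$,
\begin{equation}\label{rep}
g=v+v_1+\cR\Big(\sum_kh_k+H+e\Big),
\end{equation}
where $v_1$ is a free wave whose data at $T_0$ are supported in $\{|x|\leq2T_0\}$, and
$\|\vec v_1\|_\cH\leq C\mu(T_0)^{\frac12}T_0^{-\frac{13}6}$.
\end{lemma}

\begin{proof}
On $B_k$ the wave $v$ vanishes, and $\vec u(T_0)$ is the sum of the $k$-th bubble, the term containing $Y$, and a remainder. For the remainder, the left side of \eqref{avg} is $O(T_0^{-8/3})$. Indeed, the other bubbles are $O(\mu^{3/2})$, $\cR H$ is bounded by Lemma \ref{le:tail}, and the rest is bounded by \eqref{avg}. The term containing $Y$ satisfies \eqref{ortho} at $\Gamma^0$. The implicit function theorem and the time derivative of \eqref{ortho} give the first bound in \eqref{shift}. Hence $\|\vec P(T_0)-\vec P^0\|_\cH\leq C\mu^{1/2}T_0^{-8/3}$. The claim on $a_k^\pm$ follows from \eqref{avg}. The bound on $v_1$ follows because the term containing $Y$ is $O(\mu^{1/2}T_0^{-13/6})$ in $\cH$.
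\end{proof}

Let $S\geq T_0$, and write $J_T=[T,2T]\cap[T_0,S]$. In estimates on $J_T$, the functions $\mu,\epsilon,\eta$ are evaluated at $T$. The bootstrap assumptions are that, for all $T\geq T_0$, $t\in[T_0,S]$ and $k$,
\begin{gather}
\|H+e\|_{L^1(J_T;H^1)}\leq MT^{-\frac53},\label{B1}\\
\|h_k\|_{L^2(J_T;\cZ_k)}+\mu^{-\frac12}\|\Gamma_k''\|_{L^2(J_T)}\leq MT^{-\frac53},\label{B2}\\
\|\Gamma-\bar\Gamma\|_{L^\infty(J_T)}+T^{\frac12}\|\Gamma'-\bar\Gamma'\|_{L^2(J_T)}\leq M\eta\mu,\label{B3}\\
|a_k^\pm(t)|\leq t^{-\frac{13}6}.\label{B4}
\end{gather}

\begin{proposition}\label{pr:boot}
For $M$ and then $T_0$ large, there is $\bal$ such that $u$ is defined on $[T_0,\infty)$ and \eqref{B1}--\eqref{B4} hold for every $S$.
\end{proposition}

In Sections \ref{s:out}--\ref{s:par} we assume \eqref{B1}--\eqref{B4}, and we extend all sources by zero for $t>S$. Let $q=\Gamma'-\bar\Gamma'$. We have $|q(t)|^2\leq|q(t')|^2+2\|q\|_{L^2(t',t)}\|q'\|_{L^2(t',t)}$. Take $t'=T_0$ if $t\leq2T_0$, and average over $t'\in[t/2,t]$ otherwise. This gives
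\begin{equation}\label{speed}
|\Gamma'|^2\lesssim\mu^2t^{-2}+\eta\mu^{\frac32}t^{-\frac{13}6}=o\big(\mu^{\frac32}t^{-\frac{13}6}\big).
\end{equation}
Also, $\|\Gamma'\|_{L^2(J_T)}\lesssim\mu T^{-1/2}$ by \eqref{B3}.

\subsection{Estimates away from the bubbles}\label{s:out}

\begin{lemma}\label{le:out}
On $\{|x|\leq t/2\}$, $\vec g(t)$ coincides with an element of $\cH$ of norm $O(t^{-5/3})$. The same is true of $\vec g_k(t)$ on $B_k$. Moreover,
\begin{gather}
\|H\|_{L^1(J_T;H^1)}\leq CT^{-\frac53},\qquad
\int_{J_T}\|e\|_*\ud t\lesssim\mu^{\frac12}T^{-\frac76},\label{He}\\
|I_mH(t,x)-\tau_m(t)|\lesssim T_0^{-\frac16}t^{-m-\frac23}\qquad(x\in B_k,\ m=2,3).\label{IH}
\end{gather}
\end{lemma}

\begin{proof}
We cut the source in \eqref{rep} into the time intervals $J_T$ with $T=2^jT_0$, $j\geq0$. We include $v_1$ and $\cR(\mathbf 1_{t<T_0}H)$ in the first piece, noting that $\|f(v(t))\|_{H^1}\leq Ct^{-8/3}$. By \eqref{B1}, \eqref{B2}, the energy inequality and Lemma \ref{le:free}(ii),
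\begin{equation}\label{blocks}
g=v+\sum_{T=2^jT_0}w_T,\qquad w_T\text{ a $T$-block},\qquad[w_T]\lesssim T^{-\frac53}.
\end{equation}
By \eqref{shell}, only blocks with $T\geq t/12$ contribute on $\{|x|\leq t/2\}$. This proves the claim on $g$. The claim on $g_k$ follows, since $W_j$ and $\partial_tW_j$ are $O(\mu^{3/2}+\mu^{1/2}|\Gamma'|)$ in $C^2(B_k)$ for $j\neq k$.

Next we sum \eqref{disp}. The exponents $\frac87$, $\frac32$ and $\frac23$ are smaller than $\frac53$, so the blocks contribute only $o(1)$ to the constants in
\[
\|g\|_{L^{14/3}}\leq Ct^{-\frac87},\qquad\|g\|_{L^8}\leq Ct^{-\frac32},\qquad\|\nabla g\|_{L^3}\leq Ct^{-\frac23}.
\]
Hence $\|H\|_{H^1}\leq C\|g\|_{L^{14/3}}^{7/3}+C\|g\|_{L^8}^{4/3}\|\nabla g\|_{L^3}\leq Ct^{-8/3}$.

In $e$, write $\Box W_j=\partial_t^2W_j+f(W_j)$. Each $W_j$ appears only where $|x-z_j|\geq d$, and there it has size $O(\mu^{3/2})$ in $\dot H^1\cap\dot H^2$. By \eqref{sob}, all terms containing $f$ are $O(t^{-35/9})$ in the norm $\|\cdot\|_*$. In the same region,
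\[
|\nabla^i\partial_t^2W_j|\lesssim\big(\mu^{\frac12}|\Gamma''|+\mu^{-\frac12}|\Gamma'|^2\big)\la x\ra^{-3-i}\qquad(i=0,1).
\]
The terms in which $\Box$ differentiates $\chi(4x/t)$ have norm $O(\mu^{3/2}t^{-5/2}+\mu^{1/2}|\Gamma'|t^{-3/2})$. Thus
\[
\int_{J_T}\|e\|_*\ud t\lesssim T^{-\frac{26}9}+\mu T^{-\frac76}+\mu^{\frac32}T^{-1}\lesssim\mu^{\frac12}T^{-\frac76},
\]
because $\mu^{1/2}\geq T^{-5/3}$ and $\frac{26}9>\frac{17}6$.

Finally, $\|v\|_{L^{7/3}(\cC_{t,x})}\leq Ct^{-2/7}$. By \eqref{cone}, the sum of the blocks is $O(T_0^{-8/21}t^{-2/7})$ in the same norm. On the cone, $H$ and $f(v)$ vanish unless $r\geq t/6$. Also $\chi(4y/t)=0$ on the support of $v$. H\"older's inequality gives $|I_m(H-f(v))|\lesssim T_0^{-8/21}t^{-m-2/3}$, and \eqref{IH} follows from Lemma \ref{le:tail}.
\end{proof}

\subsection{Estimates near the bubbles}
Distinguishing $|g_k|\leq W_k$ from $|g_k|>W_k$, and using $W_k^{1/3}\simeq\mu^{1/2}\rho_k^{-1}$, we find
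\begin{equation}\label{Nk}
|N_k|\lesssim\mu^{\frac12}\rho_k^{-1}g_k^2,\qquad
|\nabla N_k|\lesssim\mu^{\frac12}\rho_k^{-1}\big(|g_k||\nabla g_k|+\rho_k^{-1}g_k^2\big).
\end{equation}
By Lemma \ref{le:out}, $\|\chi_kN_k\|_{\cZ_k}\lesssim\|g_k\|_{H^2(B_k)}^2\lesssim t^{-10/3}$. Let $\psi^k=(\psi^k_i)_i$ denote the $\psi_i$ at $\Gamma_k$. We have $\|\psi^k\|_{\cZ_k}\leq C\mu^{-1/2}$ and $\|\partial_\Gamma\psi^k\|_{\cZ_k}\leq C\mu^{-3/2}$. So \eqref{speed} gives
\begin{equation}\label{hk}
h_k=\chi_k\big(V_kg_k-\Gamma_k''\cdot\psi^k\big)+n_k,\qquad\|n_k\|_{\cZ_k}=o(t^{-\frac{13}6}).
\end{equation}

\begin{lemma}\label{le:mod}
On $[T_0,S]$,
\[
\mu^{-\frac12}|\Gamma_k''|\leq C\|\chi_kg_k\|_{\cX_k}+o(t^{-\frac{13}6}),\qquad
\lambda_k(a_k^\pm)'=\pm\nu a_k^\pm+o(t^{-\frac{13}6}).
\]
\end{lemma}

\begin{proof}
The time derivative of $\ell_{k,\zeta}(w)$ is $\ell_{k,\zeta}(\partial_tw)$ plus $\Gamma_k'/\lambda_k$ times averages of $w$ of the same type. Differentiate \eqref{ortho} twice, multiply by $\lambda_k^2$ and use \eqref{eqgk}. The main terms are $-\ell_{k,L\zeta_i}(g_k)-\lambda_k^{-1/2}\Gamma''_{k,i}$. By \eqref{avg}, \eqref{Nk} and Lemma \ref{le:out}, the other terms are $O(\mu^{1/2}t^{-5/3}|\Gamma_k''|)$, which is absorbed, and
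\[
O\big(\mu^{-\frac32}|\Gamma'|^2+\mu^{-\frac12}t^{-\frac53}|\Gamma'|+\mu^{\frac12}t^{-\frac{10}3}\big)=o(t^{-\frac{13}6}).
\]
This proves the first estimate, and in particular $|\Gamma''|\lesssim1$. For the second, differentiate $a_k^\pm$ and use \eqref{eqgk}, $LY=-\nu^2Y$ and $\la Y,\psi_i\ra=0$. The errors are those just displayed, together with exponentially small terms due to $\chi_k$.
\end{proof}

\begin{lemma}\label{le:in}
Estimate \eqref{B2} holds with a constant $C$ in place of $M$.
\end{lemma}

\begin{proof}
\emph{Step 1: the incoming field.} By \eqref{rep}, $g_k=\cR h_k+\phi_k$ on $B_k$, where
\[
\phi_k=v_1+\cR(H+e)+\sum_{j\neq k}(W_j+\cR h_j).
\]
We claim that
\begin{equation}\label{inc}
\|\tilde\chi_k\phi_k\|_{L^2(J_T;\cX_k)}\leq CT^{-\frac53}.
\end{equation}
By the Huygens principle, only sources at times in $[T/4,2T]$ contribute, and $v_1$ contributes only if $T\leq4T_0$. So $v_1+\cR(H+e)$ is bounded by Lemma \ref{le:free}(iii), Lemma \ref{le:data} and \eqref{He}. The terms $W_j$ contribute $O(\mu^{3/2}T^{1/2})=o(T^{-5/3})$.

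Let $w=\tilde\chi_k\cR h_j$ with $j\neq k$. Lemma \ref{le:free}(i) gives $\mu^{1/2}\|\rho_k^{-3}w\|_{L^2(J_T;L^2)}\lesssim\mu^{1/2}T^{-5/3}$. Cut $h_j$ into time intervals of length $d$. The wave emitted by each piece is free when it reaches $B_k$, and it stays there for a bounded time. Lemma \ref{le:free}(ii)--(iii) and summation of squares give
\[
\|w\|_{L^2(J_T;\cX_k)}+\mu^{\frac12}\|\rho_k^{-1}\nabla^2w\|_{L^2(J_T;L^2)}\lesssim T^{-\frac53}.
\]
Integration by parts shows that
\[
\|\rho_k^{-2}\nabla w\|_{L^2}^2\lesssim\|\rho_k^{-3}w\|_{L^2}\big(\|\rho_k^{-1}\nabla^2w\|_{L^2}+\|\rho_k^{-2}\nabla w\|_{L^2}\big).
\]
Therefore $\|w\|_{L^2(J_T;\cX_k)}\lesssim\mu^{1/4}T^{-5/3}=o(T^{-5/3})$, and \eqref{inc} follows.

\emph{Step 2: freezing the bubble.} Let $t_*\in J_T$ and $\vartheta(t)=\chi((t-t_*)/\sqrt T)$. Let $V_*$, $\psi^*$ and $\Pi_*$ correspond to the parameter $\bar\Gamma_k(t_*)$. On the support of $\vartheta$ we have $\Gamma_k-\bar\Gamma_k(t_*)=o(\mu)$, by \eqref{B3}. Hence
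\begin{equation}\label{freeze}
\|\chi_kV_k-V_*\|_{\cX_k\to\cZ_k}=o(1),\qquad\|\chi_k\psi^k-\psi^*\|_{\cZ_k}=o(\mu^{-\frac12}).
\end{equation}
Define on $[T_0,S]$, and extend by zero,
\[
g^\sharp=\tilde\chi_k\vartheta g_k+(1-\tilde\chi_k)\cR(\vartheta h_k),\qquad\phi=\vartheta\,\Gamma_k''\cdot\psi^*.
\]
Then $\chi_kg^\sharp=\vartheta\chi_kg_k$. By \eqref{hk}, on $[T_0,S]$,
\begin{align*}
g^\sharp-\cR(V_*g^\sharp-\phi)&=\vartheta\tilde\chi_k\phi_k+\tilde\chi_k[\vartheta,\cR]h_k\\
&\quad+\cR\big((\chi_kV_k-V_*)g^\sharp-\vartheta\,\Gamma_k''\cdot(\chi_k\psi^k-\psi^*)+\vartheta n_k\big).
\end{align*}
The value of $\tilde\chi_k\cR h_k$ at time $t$ depends only on $h_k$ on $[t-1,t]$. On such an interval $\vartheta$ varies by $O(T^{-1/2})$. We apply Lemma \ref{le:free}(i) on unit intervals and sum the squares. This bounds the commutator in $L^2\cX_k$ by $CT^{-1/2}\|h_k\|_{L^2(I;\cZ_k)}$, where $I=\{t\in[T_0,S]:|t-t_*|\leq3\sqrt T\}$. By \eqref{ortho} and \eqref{B4},
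\[
\|(1-\Pi_*)g^\sharp\|_{\cX_k}\leq C\vartheta t^{-\frac{13}6}+o(1)\|g^\sharp\|_{\cX_k}.
\]
We apply Lemma \ref{le:pot} after rescaling, use Lemma \ref{le:free}(i) and \eqref{freeze}, and absorb the terms $o(1)\|g^\sharp\|_{L^2\cX_k}$. With all time norms taken on $I$, we obtain
\[
\|\vartheta\chi_kg_k\|_{L^2\cX_k}\leq C\|\tilde\chi_k\phi_k\|_{L^2\cX_k}+C\|t^{-\frac{13}6}\|_{L^2}
+o(1)\big(\|h_k\|_{L^2\cZ_k}+\mu^{-\frac12}\|\Gamma_k''\|_{L^2}\big).
\]
Now sum the squares over points $t_*$ spaced by $\sqrt T$. By \eqref{inc} and \eqref{B2}, we get $\|\chi_kg_k\|_{L^2(J_T;\cX_k)}\leq CT^{-5/3}$. Lemma \ref{le:mod} and \eqref{hk} complete the proof.
\end{proof}

\subsection{Control of the scaling and translation parameters}\label{s:par}
The bound \eqref{B2} allows $\Gamma''$ to be much larger than $\mathbf F$. The next lemma shows that, up to a small error, the difference is the derivative of a small function.

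\begin{lemma}\label{le:ode}
There is an absolutely continuous $p:[T_0,S]\to\bR^{6K}$ such that $|p-\Gamma'|\lesssim\epsilon\mu T_0^{-1}$ at $t=T_0$, and
\[
\|p-\Gamma'\|_{L^2(J_T)}\lesssim\epsilon\mu T^{-\frac12},\qquad
\|p'-\mathbf F(t,\Gamma)\|_{L^1(J_T)}\lesssim\epsilon\mu T^{-1}.
\]
\end{lemma}

\begin{proof}
Call a term \emph{negligible} if it is $O(\epsilon\mu T^{-1})$ in $L^1(J_T)$. Fix $k$ and $i$, and put $\omega=V_k\psi^k_i$. Then
\[
G\omega=\psi_i^k,\qquad|\omega|\lesssim\mu^{\frac52}\rho_k^{-7},\qquad
\|\omega\|_{L^1}+\mu\|\partial_\Gamma\omega\|_{L^1}\lesssim\mu^{\frac12}.
\]
The identity $\la h_k,\psi_i^k\ra=\la Gh_k,\omega\ra$ can be written
\begin{equation}\label{exact}
\la\chi_k\partial_t^2W_k,\psi_i^k\ra=\la\chi_k\omega,g_k-Gh_k\ra-\la(1-\chi_k)\omega,Gh_k\ra+\la\chi_kN_k,\psi_i^k\ra .
\end{equation}
The Gram matrix of the $\psi_i$ is constant, so $\la\partial_{\Gamma_l}\psi_j,\psi_i\ra$ is antisymmetric in $(i,j)$. It is also symmetric in $(j,l)$, and therefore vanishes. Thus the left side of \eqref{exact} is $m_i\Gamma_{k,i}''+O(\mu|\Gamma''|+|\Gamma'|^2)$, and this error is negligible. The second term on the right is $O(\mu^{5/2}T^{-5/3})$ in $L^2(J_T)$, by Lemma \ref{le:free}(i). By \eqref{Nk} and Hardy's inequality, the third is $O(\mu\int\chi_k\rho_k^{-4}g_k^2)=O(\mu t^{-10/3})$. Both are negligible.

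For the remaining term, \eqref{K1} and \eqref{rep} give, on $B_k$,
\[
g_k-Gh_k=\sum_{j\neq k}W_j+\beta(v)t^{-\frac{11}3}+\Phi_0+\partial_t\Phi_1,
\]
where
\begin{align*}
\Phi_0&=I_3H-\tau_3+v_1+\cR e+\sum_{j\neq k}\cR h_j,\\
\Phi_1&=I_2H-\tau_2+I_2h_k-\frac1{8\pi^2}\int r^{-3}\int_0^rh_k(t-s,y)\ud s\ud y.
\end{align*}
We claim that, uniformly for $x\in B_k$,
\begin{equation}\label{Phi}
\|\Phi_0(\cdot,x)\|_{L^1(J_T)}\lesssim\epsilon\mu^{\frac12}T^{-1},\qquad
\|\Phi_1(\cdot,x)\|_{L^2(J_T)}\lesssim\epsilon\mu^{\frac12}T^{-\frac12}.
\end{equation}
The terms $I_mH-\tau_m$ are covered by \eqref{IH}, since $T_0^{-1/6}t^{-m-2/3}\leq\epsilon\mu^{1/2}t^{1-m}$ in both cases. The other terms of $\Phi_0$ are $O(\mu^{1/2}T^{-7/6})$ in $L^1(J_T)$. For $v_1$ this follows from Lemmas \ref{le:free}(iii) and \ref{le:data}. For $\cR e$ it follows from Lemma \ref{le:free}(iv) and \eqref{He}, and for $\cR h_j$ from Lemma \ref{le:free}(i) and \eqref{B2}. By Minkowski's inequality and \eqref{hardy}, the last two terms of $\Phi_1$ are bounded in $L^2(J_T)$ by
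\[
C\int_{B_k}r^{-2}\|h_k(\cdot,y)\|_{L^2(T-1,2T)}\ud y\lesssim\mu^{\frac12}T^{-\frac53}.
\]
This proves \eqref{Phi}.

Since $\partial_t\Phi_1=\cR H-I_3H-\tau_2'+(\cR-G)h_k$ is locally in $L^\infty_xL^2_t$, the function
\[
p_{k,i}:=\Gamma_{k,i}'-m_i^{-1}\la\chi_k\omega,\Phi_1\ra
\]
is absolutely continuous. The bounds on $p-\Gamma'$ follow from \eqref{Phi}, and at $t=T_0$ from \eqref{IH}. The term $\la\chi_k\partial_t\omega,\Phi_1\ra$ is negligible, by \eqref{Phi} and $\|\Gamma'\|_{L^2(J_T)}\lesssim\mu T^{-1/2}$. So is $\la\chi_k\omega,\Phi_0\ra$. Hence, up to negligible terms,
\[
m_ip_{k,i}'=\Big\la\chi_k\omega,\ \sum_{j\neq k}W_j+\beta(v)t^{-\frac{11}3}\Big\ra .
\]
On $B_k$ we have $W_j=15^{3/2}\lambda_j^{3/2}|z_j-z_k|^{-3}+O(\mu^{3/2}\rho_k)$. So the right side equals
\[
\Big(15^{\frac32}\sum_{j\neq k}\lambda_j^{\frac32}|z_j-z_k|^{-3}+\beta(v)t^{-\frac{11}3}\Big)\int\omega+O(\mu^3).
\]
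In case (I) the term containing $\beta(v)$ is $O(\mu t^{-8/3})$. In case (II) the sum contributes $O(\mu t^{-10/3})$. Each is negligible, and \eqref{moments} gives the result.
\end{proof}

Set $\Xi=(\Xi_1,\Xi_2)=\mu^{-1}(\Gamma-\bar\Gamma,t(p-\bar\Gamma'))$. By Lemma \ref{le:ode},
\begin{equation}\label{Xi}
t\,\Xi'=\bA\Xi+O(|\Xi_1|^2)+\varrho,\qquad\int_{J_T}|\varrho|\frac{\ud t}t\lesssim\epsilon .
\end{equation}
The error is small only on average, so we introduce the averaged variable
\[
\xi(t)=\frac1{t\eta(t)}\Big(T_0\Xi(T_0)+\int_{T_0}^t(1+\bA)\Xi(s)\ud s\Big)=\xi^++\xi^-,\qquad\xi^\pm\in E^\pm .
\]
It is $C^1$ in time and depends continuously on the data. By \eqref{Xi} and \eqref{B3},
\begin{equation}\label{Xixi}
\Xi-\eta\xi=\frac1t\int_{T_0}^t(s\,\Xi'-\bA\Xi)\ud s=O(\epsilon+\eta^2)=o(\eta).
\end{equation}
Differentiating the definition of $\xi$, and using Lemmas \ref{le:data} and \ref{le:ode} at $T_0$, we get
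\begin{equation}\label{xi}
t\xi'=(\bA+\gamma)\xi+o(1),\qquad\xi(T_0)=\alpha_0+o(1).
\end{equation}

\subsection{Closing the bootstrap argument}

\begin{proof}[Proof of Proposition \ref{pr:boot}]
Put $\mathbf b=(\xi^+,t^{13/6}a_1^+,\dots,t^{13/6}a_K^+)\in E^+\times\bR^K$. By \eqref{shift} and \eqref{xi}, $\mathbf b(T_0)=\bal+o(1)$. If $|\mathbf b(T_0)|\geq1$, set $T_\star=T_0$. Otherwise, let $T_\star$ be the supremum of the times $S$ such that $u$ and $\Gamma$ exist on $[T_0,S]$ and satisfy \eqref{B1}--\eqref{B4} and $|\xi^\pm|\leq1$ there.

On such an interval, \eqref{B1} holds with $C$ in place of $M$, by \eqref{He} and \eqref{sob}. The same is true of \eqref{B2}, by Lemma \ref{le:in}, and of \eqref{B3}, by \eqref{Xixi} and Lemma \ref{le:ode}. We fix $M$ larger than twice these constants.

By Lemma \ref{le:mod}, \eqref{xi} and \eqref{hyp}, each of $t^{13/6}|a_k^-|$ and $|\xi^-|$ has negative derivative whenever it equals $1$. These quantities are initially $o(1)$, so they stay below $1$. In the same way, each of $t^{13/6}|a_k^+|$ and $|\xi^+|$ has positive derivative whenever it equals $1$.

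If $T_0<T_\star<\infty$, then $\vec u$ is bounded in $\cH$ on $[T_0,T_\star)$ by \eqref{blocks}. So $u$ and $\Gamma$ extend beyond $T_\star$. It follows that $|\mathbf b(T_\star)|=1$, and that $|\mathbf b|$ crosses the value $1$ transversally. All the other inequalities are strict.

Suppose that $T_\star<\infty$ for all $|\bal|\leq2$. By transversality and continuous dependence, $T_\star$ is continuous in $\bal$. Then $\bal\mapsto\mathbf b(T_\star)/|\mathbf b(T_\star)|$ is a continuous map from the ball to the unit sphere. For $|\bal|=2$ we have $T_\star=T_0$, and the map is $\bal/2+o(1)$. Its restriction to the boundary therefore has degree one, which is impossible.
\end{proof}

\subsection{Proof of Theorems \ref{th:1} and \ref{th:2} from Proposition \ref{pr:boot}}\label{s:end}
The parameter space has dimension $\dim E^++K\leq13K$. Let $u$ be given by Proposition \ref{pr:boot}. Let $\tilde w_T$ be the free wave that agrees with the block $w_T$ for $t\geq2T$, and set $v_+=v+\sum_T\tilde w_T$. By \eqref{blocks},
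\[
\|\vec v_+-\vec v\|_\cH\lesssim T_0^{-\frac53},\qquad\|\vec g(t)-\vec v_+(t)\|_\cH\lesssim t^{-\frac53}.
\]
In particular $g$ is bounded in $\dot H^2$, so $\|u(t)\|_{\dot H^2}\simeq\mu^{-1}$. By \eqref{speed}, $\vec P-\sum_k(W_k,0)\to0$ in $\cE$. In case (I), $\eta(t)\to0$, so \eqref{main} follows from \eqref{B3}.

In case (II) it remains to find the limit of $\lambda_k/\mu$. Let $\delta'>0$. Keep finitely many of the $\tilde w_T$, mollify them, and add them to $v$. By \eqref{cone}, we obtain a free wave $v_{\delta'}$ with $C_c^\infty$ data such that, for large $t$ and $x\in B_k$,
\[
\|(g-v_{\delta'})(t)\|_{L^{7/3}}+\|g-v_{\delta'}\|_{L^{7/3}(\cC_{t,x})}\leq\delta't^{-\frac27}.
\]
By H\"older's inequality, $A(v_{\delta'})$ has a limit $A_+$ as $\delta'\to0$, and $t^{2/3}\int f(g(t))\to A_+$. For $T\geq t/2$, the function $\tilde w_T(t)$ is supported in $\{|x|\leq6T\}$. Poincar\'e's inequality then gives $\|(g-v_+)(t)\|_{L^{7/3}}\lesssim t^{-2/3}$. Hence $A(v_+)=A_+$.

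Applying Lemma \ref{le:tail} to $v_{\delta'}$ and letting $\delta'\to0$, we also get
\begin{equation}\label{IH2}
\lim_{t\to\infty}(t/2)^{m+\frac23}I_mH(t,x)=\frac{A_+}{16\pi^2}\qquad\text{uniformly on }B_k .
\end{equation}
Comparison with \eqref{IH} shows that $|A_+-A(v)|\lesssim T_0^{-1/6}$, so $A_+<0$.

Now repeat the proof of Lemma \ref{le:ode} with $A_+$ in place of $A(v)$ in the definitions of $\tau_m$, $\mathbf F$ and $\bar\Gamma$, and with \eqref{IH2} in place of \eqref{IH}. The matrix $\bA$ is unchanged. The new function $\Xi$ differs from the old one by $O(T_0^{-1/6})$, so it is $O(T_0^{-1/12})$. All the other errors in that proof carry a factor $T^{-1/6}$. Therefore \eqref{Xi} now holds with $\int_T^{2T}|\varrho|\ud t/t\to0$ as $T\to\infty$. The eigenvalues of $\bA$ are positive, so we can integrate \eqref{Xi} from $t=\infty$. This gives
\[
\limsup_{t\to\infty}|\Xi|\lesssim\limsup_{t\to\infty}|\Xi|^2,
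\]
and thus $\Xi\to0$. In other words, $t^{10/3}\lambda_k\to c(v_+)$ and $t^{10/3}(y_k-z_k)\to0$. This proves \eqref{main}.

Finally, suppose that $K=1$, $z_1=0$, and that $v$ and $\vec\varphi$ are radial. We restrict $\alpha_0$ to the two components associated with $\lambda_1$. The solution is then radial, and the translation components of $\Gamma$, $p$ and $\xi$ vanish identically. The same proof applies with three parameters. \qed

\end{document}
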